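\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\AZ}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[Removability and rectifiability in Carnot groups]
{Failure of the rectifiability criterion for removable sets of Lipschitz
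harmonic functions in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact subset of $\R^d$ with finite $(d-1)$-dimensional measure is removable
for Lipschitz harmonic functions if and only if it is purely unrectifiable. We
show that both implications are false in the first Heisenberg group. Every
non-abelian Carnot group contains a purely unrectifiable compact set of finite
measure in codimension one which is not removable. The first Heisenberg group
contains a removable compact set of positive measure which lies on an intrinsic
Lipschitz graph. On the other hand, AD-regular uniformly disconnected sets of
codimension one are always removable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the geometry of removable sets for Lipschitz harmonic
functions when the Laplacian is replaced by a sub-Laplacian. In $\R^d$, a compact
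set $E$ with $\HH^{d-1}(E)<\infty$ is removable if and only if it is purely
unrectifiable. This is due to David and Mattila \cite{DM} for $d=2$, and to
Nazarov, Tolsa and Volberg \cite{NToV} in general. The latter work relies on the
theorem of Eiderman, Nazarov and Volberg \cite{ENV}, which takes care of the
measures with vanishing lower density.

Let $\G$ be a non-abelian Carnot group, with Lie algebra
$V_1\oplus V_2\oplus\cdots$, dilations $\delta_r$ and homogeneous dimension
$Q=\sum_j j\dim V_j$. Fix an inner product on $V_1$ and an orthonormal basis
$X_1,\dots,X_n$, regarded as left invariant vector fields. We write
$$\nabla=(X_1,\dots,X_n),\qquad \Delta=X_1^2+\dots+X_n^2,\qquad s=Q-1.$$
Balls, Lipschitz functions and Hausdorff measures refer to the
Carnot--Carath\'eodory distance $d$, and solutions of $\Delta f=0$ are called
harmonic. A compact set $E\subset\G$ is \emph{removable} if, for every open set
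$D$, every locally Lipschitz function on $D$ which is harmonic in $D\setminus E$
is harmonic in $D$.

A closed set $S$ is \emph{$s$-AD-regular} if $\HH^s(S\cap B(p,r))\approx r^s$ for
$p\in S$ and $0<r<\diam S$. The role of Lipschitz hypersurfaces in $\G$ is played
by the intrinsic Lipschitz graphs of codimension one \cite{FSSC,FS}, which are
$s$-AD-regular \cite{FS}. A set is \emph{purely unrectifiable} if it meets each of
these graphs in an $\HH^s$-null set.

Chousionis and Mattila \cite{CM} proved that $s$ is the critical dimension for
removability in the Heisenberg groups, and they found removable self-similar sets
with positive $\HH^s$ measure. Chousionis, Magnani and Tyson \cite{CMaT} extended
this to Carnot groups. In the first Heisenberg group $\He$, closed subsets of
positive measure of an intrinsic Lipschitz graph are known to be non-removable
when the graph has some additional regularity, by results of Chousionis,
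F\"assler and Orponen \cite{CFO} and of F\"assler and Orponen \cite{FO}. Without
such regularity the Riesz transform may be unbounded in $L^2$, as shown by
Chousionis, Li and Young \cite{CLY}. See also \cite{Bo} for a description of the
removable sets in terms of a capacity.

The problem behind these works is whether the Euclidean criterion survives:
\emph{is a compact set with finite $\HH^s$ measure removable if and only if it is
purely unrectifiable?} As far as we know, both implications were open, even in
$\He$. We disprove both.

\begin{ltheorem}\label{thmA}
Let $\G$ be any non-abelian Carnot group. There is a compact set $E\subset\G$
with $0<\HH^{s}(E)<\infty$ which is not removable and satisfies
$\HH^s(E\cap S)=0$ for every $s$-AD-regular set $S$. In particular, $E$ is purely
unrectifiable.
\end{ltheorem}

\begin{ltheorem}\label{thmB}
There is a removable compact set $F\subset\He$ with $0<\HH^3(F)<\infty$ which is
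contained in an intrinsic Lipschitz graph.
\end{ltheorem}

Thus the criterion of \cite{DM,NToV} holds in no Carnot group other than $\R^d$.
We do not know if Theorem \ref{thmB} has an analogue in the higher Heisenberg
groups.

In $\He$, the set in Theorem \ref{thmA} is a Cantor set with very large gaps. Our
last result says that it cannot be replaced by a regular Cantor set. A set is
\emph{uniformly disconnected} if there is $\ve>0$ such that no two distinct points
$p,q$ of the set can be joined in it by a finite chain with steps shorter than
$\ve\,d(p,q)$.

\begin{ltheorem}\label{thmC}
Every compact, $s$-AD-regular and uniformly disconnected subset of $\G$ is
removable.
\end{ltheorem}

This applies to all strongly separated self-similar sets of dimension $s$, while
\cite{CM,CMaT} deal with particular families.

The idea for Theorems \ref{thmA} and \ref{thmB} comes from the work of
Conde-Alonso, Mourgoglou and Tolsa \cite{CMT}, who extended \cite{ENV} to
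gradients $T\mu$ of single layer potentials with non-antisymmetric kernels. They
expand $T\mu$ in martingale differences along a sparse filtration, and compare
each difference with the field of a simpler, absolutely continuous measure. For
this they need the mean of $T(\chi_P\mu)$ over a cube $P$ to be negligible, which
they obtain by freezing the coefficients.

In a non-abelian group that mean is not negligible. When $\G$ has no Euclidean
factor, it can be steered into any half-space by changing the shape of the
measure. For Theorem \ref{thmA} we alternate high and low densities, as in the
filtration of \cite{CMT}, and we use the mean as a restoring force which keeps
$T\mu$ bounded. The estimate is a Lyapunov inequality of the kind familiar from
Markov chains. A Cantor construction of similar shape was used by Jaye and Nazarov
\cite{JN} for the kernel $\bar z/z^2$, where the mechanism is the vanishing of the
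field of a disc in its interior.

For Theorem \ref{thmB} we build a measure $\mu$ for which the means are summable,
while the squares of the martingale differences are not. The closest earlier
result is that of \cite{CLY}, based on a construction of Naor and Young \cite{NY},
and like these authors we exploit vertical oscillations at many scales. Their
theorem does not give removability, for which one has to exclude every bounded
density $g$ with $T(g\mu)$ bounded. The martingale decomposition allows us to do
so. Theorem \ref{thmC} follows from the minimum principle.

\subsection*{Notation}
The symbol $a\lesssim b$ stands for $a\le Cb$, where $C$ depends only on $\G$ and
$\Delta$ unless we say otherwise, and $a\approx b$ stands for a two-sided bound.
The identity of $\G$ is denoted by $0$. Integrals with no specified measure are
taken with respect to Haar measure.

\section{Gradients of single layer potentials and removable sets}

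We use the following facts, for which we refer to \cite{Fo,BLU}. The operator
$\Delta$ is hypoelliptic and satisfies the strong minimum principle. It has a
unique fundamental solution $\EE$ vanishing at infinity. This function is
negative, smooth away from $0$ and homogeneous of degree $2-Q$, and
$\EE(p^{-1})=\EE(p)$. A locally integrable function $f$ agrees a.e.\ with a
Lipschitz function if and only if $\nabla f\in L^\infty$.

Put $K=\nabla\EE$. For a compactly supported signed measure $\nu$, let
$$U\nu(p)=\int\EE(q^{-1}p)\,d\nu(q),\qquad
T\nu(p)=\nabla U\nu(p)=\int K(q^{-1}p)\,d\nu(q).$$
Then $\Delta U\nu=\nu$, and $U\Delta f=f$ if $f$ has compact support. By
homogeneity, $|K(q^{-1}p)|\lesssim d(p,q)^{-s}$, and
\begin{equation}\label{eqcz}
|K(q^{-1}p)-K(q'^{-1}p)|+|K(p^{-1}q)-K(p^{-1}q')|\lesssim
\frac{d(q,q')}{d(p,q)^{s+1}}
\end{equation}
whenever $d(q,q')\le d(p,q)/2$. The next two lemmas are standard (compare
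\cite{CM,CMaT}), and we include the short proofs.

\begin{lemma}\label{lemrep}
A compact set $E$ with $\HH^s(E)<\infty$ is non-removable if and only if there is
a non-zero $g\in L^\infty(\HH^s|_E)$ such that $T(g\,\HH^s|_E)\in L^\infty(\G)$.
\end{lemma}

\begin{proof}
If $g$ exists, then $U(g\,\HH^s|_E)$ shows that $E$ is not removable. Conversely,
let $f$ be locally Lipschitz in $D$ and harmonic in $D\setminus E$, and let
$\vphi\in C_c^\infty(D)$. Cover $E\cap\supp\vphi$ by finitely many balls with
radii $r_i<\ve$ and $\sum r_i^s\lesssim\HH^s(E\cap\supp\vphi)+\ve$. Take a
Lipschitz function $0\le\psi\le1$ which equals $1$ on these balls, vanishes outside
their doubles, and satisfies $\int|\nabla\psi|\lesssim\sum r_i^s$. Then
$\langle\Delta f,\vphi\rangle=-\int\nabla f\cdot\nabla(\vphi\psi)$, and letting
$\ve\to0$ we get
$$|\langle\Delta f,\vphi\rangle|\lesssim
\|\nabla f\|_{L^\infty(\supp\vphi)}\,\|\vphi\|_\infty\,\HH^s(E\cap\supp\vphi).$$
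So $\Delta f$ is a measure with locally bounded density with respect to
$\HH^s|_E$. If $\Delta f\ne0$, choose $\vphi$ with $\vphi\Delta f\neq0$. We have
\begin{equation}\label{eqloc}
T(\vphi\,\Delta f)=\nabla(\vphi f)-T\bigl(2\nabla\vphi\cdot\nabla f+f\Delta\vphi\bigr),
\end{equation}
and the right hand side is bounded because $K$ is locally integrable.
\end{proof}

In particular, a non-removable set of finite measure is always detected by a
Lipschitz function defined on the whole of $\G$.

\begin{lemma}\label{lemtrunc}
Suppose that $\|T\nu\|_{L^\infty(\G)}\le A$ and $|\nu|(B(p,r))\le Ar^s$ for all
$p,r$. Then $|T(\chi_{\G\setminus B(p,r)}\nu)(p)|\lesssim A$ for all $p,r$.
\end{lemma}

\begin{proof}
Let $B=B(p,r)$. By Fubini, the mean of $|T(\chi_B\nu)|$ over $B(p,r/2)$ is at most
$CA$. By \eqref{eqcz}, the oscillation of $T(\chi_{\G\setminus B}\nu)$ on
$B(p,r/2)$ is at most $CA$. Now average $T\nu$ over $B(p,r/2)$.
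\end{proof}

\section{The mean of $T\nu$ with respect to $\nu$}

In this section we assume that
\begin{equation}\label{eqnocenter}
\text{$V_1$ contains no non-zero central element.}
\end{equation}
We call a measure \emph{smooth} if it has a non-negative density in
$C_c^\infty(\G)$. For such a measure $T\nu$ is continuous and bounded. In $\R^d$
one has $\int T\nu\,d\nu=0$ by antisymmetry. Here the situation is the opposite.

\begin{lemma}\label{lemdrift}
There are $c_0>0$ and a finite family $\NN$ of smooth probability measures
supported in $B(0,1/2)$ such that, for every $v\in\R^n$, some $\nu\in\NN$ satisfies
$$v\cdot\int T\nu\,d\nu\le -c_0|v|.$$
\end{lemma}

\begin{proof}
Dilating $\nu$ multiplies $\int T\nu\,d\nu$ by a positive number. Hence, by the
compactness of the unit sphere, it suffices to find for each unit vector $v$ a
smooth measure with $v\cdot\int T\nu\,d\nu<0$. Suppose that there is none.

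Let $\iota$ be the automorphism of $\G$ which acts on $V_j$ as $(-1)^j$. It
preserves $\Delta$ and Haar measure, so $\EE\circ\iota=\EE$ and $K\circ\iota=-K$.
Replacing $\nu$ by its image under $\iota$ changes the sign of $\int T\nu\,d\nu$.
Therefore $v\cdot\int T\nu\,d\nu=0$ for all smooth $\nu$.

Put $X=\sum v_iX_i$. The quadratic form $f\mapsto\int f\,XUf$ vanishes on
non-negative test functions, and thus on all test functions, by polarization.
Taking $f=\Delta\vphi$ gives $\int X\vphi\,\Delta\vphi=0$ for all
$\vphi\in C_c^\infty(\G)$. Since $\Delta$ is symmetric and $X$ is antisymmetric,
another polarization yields
$$0=\Delta X-X\Delta=\sum_i(X_iY_i+Y_iX_i),\qquad Y_i=[X_i,X]\in V_2.$$
The principal symbol at $0$ must vanish, that is, $\sum_i\xi(X_i)\,\xi(Y_i)=0$ for
every linear functional $\xi$ on the Lie algebra. The restrictions of $\xi$ to
$V_1$ and $V_2$ can be chosen independently, so $Y_i=0$ for all $i$. Then $X$ is
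central, contrary to \eqref{eqnocenter}.
\end{proof}

Denote $M=\max_{\nu\in\NN}\|T\nu\|_\infty$, and fix $\gamma>0$ with
$\gamma M\le1/6$ and $19\gamma M^2\le c_0/2$. Let $c_1=\gamma c_0/2\in(0,1)$. For
$|v|<1$, let $\nu_v$ be a measure given by Lemma \ref{lemdrift}, and set
$$\Phi(v)=\frac1{1-|v|^2},\qquad \theta_v=\frac{\gamma}{\Phi(v)}.$$

\begin{lemma}\label{lemlyap}
Let $|v|<1$. The function $v+\theta_vT\nu_v$ takes values in the open unit ball,
$\Phi(v+\theta_vT\nu_v)\le2\Phi(v)$ everywhere, and
$$\int\Phi(v+\theta_vT\nu_v)\,d\nu_v\le(1-c_1)\,\Phi(v)+3.$$
\end{lemma}

\begin{proof}
We have $1-|v+\theta_vT\nu_v|^2=(1-|v|^2)(1-\zeta)$, where
$$\zeta=2\gamma\,v\cdot T\nu_v+\gamma^2(1-|v|^2)|T\nu_v|^2,\qquad
|\zeta|\le3\gamma M\le\tfrac12.$$
This gives the first two assertions, and also the third when $|v|<1/2$, since then
$2\Phi(v)<3$. For $|v|\ge1/2$ we use $(1-\zeta)^{-1}\le1+\zeta+2\zeta^2$ to get
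$$\int\Phi(v+\theta_vT\nu_v)\,d\nu_v\le
\bigl(1-2\gamma c_0|v|+19\gamma^2M^2\bigr)\Phi(v)\le(1-c_1)\Phi(v).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thmA}}

\subsection{One step of the construction}
We continue to assume \eqref{eqnocenter}. A non-zero smooth measure $\sigma$ is
\emph{admissible} if $|T\sigma|<1$ on $\supp\sigma$. In this case we write
$$V(\sigma)=\int\Phi(T\sigma)\,d\sigma.$$
We will cut $\sigma$ into small pieces, which have low $s$-dimensional density,
and compress each piece. Its new shape and density are dictated by the value of
$T\sigma$ on the piece.

\begin{lemma}\label{lemstep}
Let $\sigma$ be admissible and $0<\ve<1/10$. There are $0<\ell<\ve$, a finite
$\ell$-separated set $\{p_i\}\subset\supp\sigma$, radii $0<r_i\le\ve\ell$, and an
admissible measure $\sigma'$ with the same mass as $\sigma$ and supported in
$\bigcup_iB(p_i,r_i/2)$, such that
\begin{itemize}
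\item[(a)] $\|T\sigma'\|_\infty\le\max(2,\|T\sigma\|_\infty+\ve)$,
\item[(b)] $V(\sigma')\le(1-c_1)V(\sigma)+4$,
\item[(c)] $\gamma\sum_ir_i^s\le V(\sigma)+1$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\sigma$, and $o(1)$ refers to
$\ell\to0$. Let $\{p_i\}$ be a maximal $\ell$-separated subset of $\supp\sigma$.
Split $\supp\sigma$ into Borel sets $A_i$ with
$$\supp\sigma\cap B(p_i,\ell/2)\subset A_i\subset B(p_i,\ell).$$
Put $m_i=\sigma(A_i)>0$ and $v_i=T\sigma(p_i)$, and define $r_i$ by
$m_i=\theta_{v_i}r_i^s$. The vectors $v_i$ lie in a compact subset of the open unit
ball which does not depend on $\ell$. Since $m_i\lesssim\ell^{s+1}$, we have
$r_i\lesssim\ell^{1+1/s}$, and so $r_i\le\ve\ell$ for small $\ell$.

Let $\sigma_i$ be the image of $m_i\nu_{v_i}$ under $q\mapsto p_i\,\delta_{r_i}q$,
and let $\sigma'=\sum_i\sigma_i$. By homogeneity,
\begin{equation}\label{eqself}
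T\sigma_i(p_i\,\delta_{r_i}q)=\theta_{v_i}T\nu_{v_i}(q).
\end{equation}
The size estimate for $K$ gives
\begin{equation}\label{eqfar}
|T\sigma_i(p)|\lesssim m_i\,\ell^{-s}\lesssim\ell\qquad\text{if }d(p,p_i)\ge\ell/2.
\end{equation}

Let $p\in\G$, and let $p_i$ be a point of the net closest to $p$. We claim that
\begin{equation}\label{eqapprox}
|T\sigma'(p)-T\sigma(p)-T\sigma_i(p)|\lesssim\ell\log(1/\ell).
\end{equation}
Indeed, the measures $\sigma_l$ and $\sigma|_{A_l}$ have the same mass and are
concentrated in $B(p_l,\ell)$. So, by \eqref{eqcz},
$$\sum_{l:\,d(p,p_l)>4\ell}\bigl|T\sigma_l(p)-T(\sigma|_{A_l})(p)\bigr|
\lesssim\int_{d(p,q)>3\ell}\frac{\ell}{d(p,q)^{Q}}\,d\sigma(q)
\lesssim\ell\log(1/\ell).$$
The number of remaining indices is bounded. For each of them
$|T(\sigma|_{A_l})(p)|\lesssim\ell$, because $\sigma$ has bounded density.
Finally, \eqref{eqfar} applies to every $\sigma_l$ with $l\ne i$, and to $\sigma_i$
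too if $d(p,p_i)>4\ell$. This proves \eqref{eqapprox}.

If $d(p,p_i)\ge\ell$, then \eqref{eqfar} and \eqref{eqapprox} give
$|T\sigma'(p)|\le|T\sigma(p)|+o(1)$. Otherwise $T\sigma(p)=v_i+o(1)$, and
$|T\sigma'(p)|\le1+\gamma M+o(1)$ by \eqref{eqself}. Thus (a) holds for small
$\ell$. Moreover,
$$T\sigma'(p_i\,\delta_{r_i}q)=v_i+\theta_{v_i}T\nu_{v_i}(q)+o(1)$$
uniformly in $i$ and $q\in\supp\nu_{v_i}$. By Lemma \ref{lemlyap}, the main term
stays in a fixed compact subset of the open unit ball. Hence $\sigma'$ is
admissible for small $\ell$, and
$$V(\sigma')\le(1-c_1)\sum_im_i\Phi(v_i)+3\,\sigma(\G)+o(1).$$
We will only use measures of mass at most $1$, and we include this requirement in
the definition of admissibility. Since
$\gamma\sum_ir_i^s=\sum_im_i\Phi(v_i)=V(\sigma)+o(1)$, we obtain (b) and (c).
\end{proof}

\subsection{The limit set}
Let $\mu_0$ be a small multiple of a measure from $\NN$, so that
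$\|T\mu_0\|_\infty<1$. Let $\overline{B}(0,1)$ be the only ball of generation $0$.
Given $\mu_{j-1}$, apply Lemma \ref{lemstep} with a number $\ve_j<2^{-j}/10$ which
is smaller than half of every radius of generation $j-1$. We obtain a measure
$\mu_j$, a number $\ell_j$, and closed balls $\overline B(p_i,r_i)$, which form
generation $j$. Their union $E_j$ is contained in $E_{j-1}$. Set $E=\bigcap_jE_j$.

By (b), the sequence $V(\mu_j)$ is bounded. So, by (c),
\begin{equation}\label{eqsum}
\sup_j\sum_{\text{generation }j}r_i^s<\infty,
\end{equation}
and $\HH^s(E)<\infty$. By (a), the functions $U\mu_j$ are $3$-Lipschitz. Along a
subsequence, $\mu_j$ converges weakly to a non-zero measure $\mu$ on $E$, and
$U\mu_j-U\mu_j(0)$ converges locally uniformly to a Lipschitz function $u$ with
$\Delta u=\mu$. Hence $E$ is not removable, and $\HH^s(E)>0$ by Lemma
\ref{lemrep}.

Let $S$ be $s$-AD-regular and $p\in E\cap S$. If $\overline B(p_i,r_i)$ is the ball
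of generation $j$ containing $p$, then $B(p,\ell_j/2)$ meets no other ball of that
generation. Thus
$$\HH^s\bigl(E\cap S\cap B(p,\ell_j/2)\bigr)\le\HH^s\bigl(S\cap B(p,3r_i)\bigr)
\le C_S\,\ve_j^s\,\ell_j^s.$$
So $E\cap S$ contains no density point for the doubling measure $\HH^s|_S$, and
$\HH^s(E\cap S)=0$. This proves Theorem \ref{thmA} under the assumption
\eqref{eqnocenter}.

\subsection{Groups with a Euclidean factor}
In general, let $Z$ be the space of central elements of $V_1$, and let $l=\dim Z$.
The orthogonal complement of $Z$ in $V_1$ generates a non-abelian Carnot group
$\G'$ satisfying \eqref{eqnocenter}. We have $\G=\G'\times\R^l$,
$\Delta=\Delta_{\G'}+\Delta_{\R^l}$ and $s=s'+l$.

Let $E'\subset\G'$ and $u$ be as above, and put $E=E'\times[0,1]^l$. The function
$(p,x)\mapsto u(p)$ on $\G'\times(0,1)^l$ shows that $E$ is not removable. The
product of a ball of radius $r$ in $\G'$ and a cube of side $\rho\ge r$ can be
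covered by $C(\rho/r)^l$ balls of radius $r$. Taking $\rho=1$ and using
\eqref{eqsum}, we get $\HH^s(E)<\infty$. Taking $\rho=\ell_j$, we get
$\HH^s(E\cap S\cap B(p,\ell_j/2))\le C_S\,\ve_j^{s'}\ell_j^s$ for $p\in E\cap S$.
We conclude as before. \qed

\section{A periodic model in the Heisenberg group}

\subsection{Intrinsic graphs}
We identify $\He$ with $\R^3$, with the product
$$(x,y,t)(x',y',t')=\bigl(x+x',\,y+y',\,t+t'+2(xy'-yx')\bigr).$$
Then $X_1=\partial_x-2y\partial_t$, $X_2=\partial_y+2x\partial_t$ and $s=3$. In this
section and the next one we use the equivalent distance $d(p,q)=\|q^{-1}p\|$, where
$\|(x,y,t)\|^4=(x^2+y^2)^2+t^2$. Here $\EE=-c\|\cdot\|^{-2}$, so the first
component of $K$ is a constant multiple of
$$k(x,y,t)=\frac{x(x^2+y^2)-yt}{\|(x,y,t)\|^6}.$$
Fix a smooth function $\omega$ on $[0,\infty)$ which equals $1$ on $[0,1/2]$ and
$0$ on $[1,\infty)$. For $0<r<R$, let
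$$k_{r,R}(p)=k(p)\bigl(\omega(\|p\|/R)-\omega(\|p\|/r)\bigr).$$
Both $k$ and $k_{r,R}$ change sign under $(x,y,t)\mapsto(-x,-y,t)$.

We identify $\W=\{x=0\}$ with the $(y,t)$-plane, and denote area by $|\cdot|$. Put
$e_a=(a,0,0)$. If $w,w'\in\W$ and $w-w'=(\eta,\tau)$, then
\begin{equation}\label{eqgroup}
(w'e_{a'})^{-1}(we_a)=\bigl(a-a',\,\eta,\,\tau-2(a+a')\eta\bigr).
\end{equation}
The intrinsic graph of a function $h$ on a subset of $\W$ is the image of the map
$f(w)=we_{h(w)}$. If $d(f(w),f(w'))\le r$, then \eqref{eqgroup} gives
$|\eta|\le r$ and $|\tau-4h(w')\eta|\le3r^2$. So, for any Borel function $h$,
\begin{equation}\label{eqgrowth}
|f^{-1}(B(p,r))|\lesssim r^3\qquad\text{for all $p\in\He$, $r>0$.}
\end{equation}

The function $h$ is \emph{intrinsic Lipschitz} if, for some $\beta<1$,
\begin{equation}\label{eqcone}
|h(w)-h(w')|\le\beta\,d(f(w),f(w'))\qquad\text{for all $w,w'$.}
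\end{equation}
This is a restatement of the usual cone condition. By the extension theorem in
\cite{FSSC}, any such function extends to an intrinsic Lipschitz function on $\W$.
The triangle inequality and \eqref{eqcone} give
$$(1-\beta)\,d(f(w),f(w'))\le d(we_{h(w')},w'e_{h(w')}).$$
So, when $h$ is defined on all of $\W$, \eqref{eqgrowth} can be reversed for $p$ in
the graph, with a constant depending on $\beta$. It follows that $\HH^3$ on an
intrinsic Lipschitz graph is comparable to the image of area under $f$.

\subsection{The field of a family of strips}
For $L\ge100$, let
$$I_0=[12,L-12]+2L\mathbb Z,\qquad I_1=I_0+L.$$
Our model is the intrinsic graph of the function which equals $i$ on
$\R\times I_i$, for $i=0,1$. In view of \eqref{eqgroup}, for $i,i'\in\{0,1\}$ we set
$$\kappa^{r,R}_{ii'}(\tau)=\int_\R k_{r,R}\bigl(i-i',\eta,\tau-2(i+i')\eta\bigr)\,d\eta.$$
For $\tau\ne0$ we define $\kappa_{ii'}(\tau)$ in the same way, with $k$ in place of
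$k_{r,R}$. The truncated field of the model and its adjoint are given, for
$t\in I_i$, by
$$\Psi_{r,R}(t)=\sum_{i'}\int_{I_{i'}}\kappa^{r,R}_{ii'}(t-t')\,dt',\qquad
\Psi^*_{r,R}(t)=\sum_{i'}\int_{I_{i'}}\kappa^{r,R}_{i'i}(t'-t)\,dt'.$$
We extend both functions by $0$ to $\R$. They are $2L$-periodic.

\begin{lemma}\label{lemkappa}
We have $|\kappa_{ii'}^{r,R}(\tau)|\lesssim\min(|\tau|^{-1},|\tau|^{-3/2})$,
uniformly in $r$ and $R$. Also, with $J=\int_\R\eta^2(1+\eta^4)^{-3/2}d\eta$,
\begin{equation}\label{eqasym}
\kappa_{ii'}(\tau)=-2i'J\,|\tau|^{-3/2}+O(|\tau|^{-5/2})\qquad\text{for }|\tau|\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=i-i'$ and $c=2(i+i')$. If $c=0$, the integrands are odd in $\eta$ and
there is nothing to prove. Let $c\in\{2,4\}$. For $|\tau|\le1$,
$$\|(\xi,\eta,\tau-c\eta)\|^2\gtrsim\eta^2+|\tau-c\eta|\gtrsim\tau^2+|\tau-c\eta|,$$
and $|k_{r,R}|\lesssim\|\cdot\|^{-3}$ yields the bound $C|\tau|^{-1}$.

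For $|\tau|\ge1$, homogeneity gives
$\kappa_{ii'}(\tau)=|\tau|^{-1}\Theta(|\tau|^{-1/2})$, where
$$\Theta(\ve)=\int k(\ve\xi,\eta,\pm1-\ve c\eta)\,d\eta$$
and $\pm$ is the sign of $\tau$. For $|\ve|\le1$, the integrand and its first three
derivatives in $\ve$ are $O((1+|\eta|)^{-3})$. The change of variable
$\eta\mapsto-\eta$ shows that $\Theta$ is odd. Hence
$\Theta(\ve)=\Theta'(0)\ve+O(|\ve|^3)$. The same argument applies to the truncated
kernels, with uniform constants, and gives the bound $C|\tau|^{-3/2}$.

It remains to compute $\Theta'(0)$. At the point $(0,\eta,\pm1)$,
$$\partial_xk=\frac{\eta^2}{(1+\eta^4)^{3/2}},\qquad
\eta\,\partial_tk=-\frac{\eta^2}{(1+\eta^4)^{3/2}}+\frac{3\eta^2}{(1+\eta^4)^{5/2}}.$$
Differentiating $\int\eta^2(t^2+\eta^4)^{-3/2}d\eta=Jt^{-3/2}$ at $t=1$, we find
$\int\eta^2(1+\eta^4)^{-5/2}d\eta=J/2$. Thus $\Theta'(0)=\xi J-cJ/2=-2i'J$.
\end{proof}

\begin{lemma}\label{lemmodel}
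As $r\to0$ and $R\to\infty$, the functions $\Psi_{r,R}$ and $\Psi^*_{r,R}$ converge
in $L^4(0,2L)$ to functions $\Psi$ and $\Psi^*$. There is an absolute constant
$L_0\ge100$ such that, for $L\ge L_0$,
$$\Bigl|\int_0^{2L}\Psi\Bigr|+\int_0^{2L}\bigl(|\Psi^*|^2+|\Psi^*|^4+|\Psi|^4\bigr)
\lesssim1,\qquad\int_0^{2L}|\Psi|^2\gtrsim\log L.$$
\end{lemma}

\begin{proof}
Let $t\in I_i$ and $\rho=\dist(t,\R\setminus I_i)$. The restriction of $k_{r,R}$ to
$\W$ is odd in $y$, so $\int_\R\kappa_{ii}^{r,R}=0$. Therefore
$$\Psi_{r,R}(t)=\int_{I_{1-i}}\kappa^{r,R}_{i,1-i}(t-t')\,dt'
-\int_{\R\setminus I_i}\kappa^{r,R}_{ii}(t-t')\,dt',$$
and similarly for $\Psi^*_{r,R}$. In these integrals $|t-t'|\ge\rho$. By Lemma
\ref{lemkappa}, both functions are bounded by $C(1+\log^+(1/\rho))$. By dominated
convergence they converge in $L^4(0,2L)$, and the limits are given by the same
formulas with $\kappa$ in place of $\kappa^{r,R}$.

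The set where $\rho<1$ contributes $O(1)$ to all the integrals in the statement.
Let $\rho\ge1$. The complement of $I_0\cup I_1$ consists of intervals of length
$24$ centered at the points of $L\mathbb Z$, so the integral of $|t-t'|^{-3/2}$ over
it is $O(\rho^{-3/2})$. Inserting \eqref{eqasym}, we obtain
$$\Psi(t)=(-1)^{i+1}\,2J\int_{I_{1-i}}\frac{dt'}{|t-t'|^{3/2}}+O(\rho^{-3/2}),
\qquad \Psi^*(t)=O(\rho^{-3/2}).$$
For the second estimate, note that $\kappa_{10}$ and $\kappa_{00}$ have no main
term, while the main terms of $\kappa_{01}$ and $\kappa_{11}$ cancel. The main term
of $\Psi$ is comparable to $\rho^{-1/2}$ in modulus, and it changes sign under
$t\mapsto t+L$. The lemma follows.
\end{proof}

The model discards a proportion $24/L$ of the plane, while its field has variance
at least $c\log L/L$. This logarithm is the source of Theorem \ref{thmB}.

\section{Proof of Theorem \ref{thmB} by martingale differences}

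\subsection{The set $F$}
For $j\ge1$, let $L_j=L_0\,j\log^2(j+2)$, so that
\begin{equation}\label{eqL}
\sum_j\frac1{L_j}<\infty,\qquad\sum_j\frac{\log L_j}{L_j}=\infty.
\end{equation}
We define inductively compact sets $\Omega_j\subset\W$, locally constant functions
$h_j$ on $\Omega_j$, finite partitions $\DD_j$ of $\Omega_0$, and numbers
$$0<a_j<\lambda_{j-1}/10,\qquad0<\lambda_j<a_j/10.$$
We start with $\Omega_0=[0,1]^2$, $h_0=0$, $\DD_0=\{\Omega_0\}$, $a_0=1$ and
$\lambda_0=1/20$. From now on $L^p$ norms are taken with respect to area on
$\Omega_0$, and $\Ex_j$ is the conditional expectation associated with $\DD_j$.

At step $j$ we use the model with $L=L_j$. For $w=(y,t)\in\Omega_{j-1}$, put
$$\tau_j(w)=\frac{t-4h_{j-1}(w)\,y}{a_j^2}.$$
Let $\Omega_j$ be the set of $w\in\Omega_{j-1}$ with $\tau_j(w)\in I_0\cup I_1$. It
is a finite union of possibly degenerate polygons. On $\Omega_j$ we set
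$$h_j=h_{j-1}+a_j\,\chi_{I_1}(\tau_j),\qquad f_j(w)=we_{h_j(w)}.$$
Distinct values of $h_j$ differ by at least $a_j$. Let
$k_j=k_{\lambda_j,\lambda_{j-1}}$, and let $T_j$ be the integral operator on
$\Omega_0$ whose kernel is
$$H_j(w,w')=k_j\bigl(f_j(w')^{-1}f_j(w)\bigr)\quad\text{for }w,w'\in\Omega_j,$$
and $0$ elsewhere. Finally, with $r=\lambda_j/a_j$ and $R=\lambda_{j-1}/a_j$, let
$\psi_j=\Psi_{r,R}\circ\tau_j$ and $\psi_j^*=\Psi^*_{r,R}\circ\tau_j$ on $\Omega_j$,
and extend them by $0$.

We choose first $a_j$, then $\lambda_j$, and then $\DD_j$, so that the following
conditions hold.
\begin{itemize}
\item[(i)] We have $|\Omega_j|\ge(1-25/L_j)|\Omega_{j-1}|$,
$\|\psi_j\|_4+\|\psi_j^*\|_4\lesssim1$, and
$$|\Ex_{j-1}\psi_j|+\Ex_{j-1}|\psi_j^*|^2\lesssim\frac1{L_j},\qquad
\Ex_{j-1}|\psi_j|^2\gtrsim\frac{\log L_j}{L_j}\,\chi_{\Omega_{j-1}}.$$
\item[(ii)] If $j\ge2$, then $k_{j-1}(q^{-1}p)$ changes by at most $2^{-j}$ when $p$
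and $q$ are moved by a distance at most $2a_j$.
\item[(iii)] Let $Z_j$ be the set of points at Euclidean distance at most
$6\lambda_j$ from $\partial\Omega_j$ or from the boundary of a cell of $\DD_{j-1}$.
Then $|Z_j|^{1/4}\|\vphi\|_\infty\le2^{-j}\|\vphi\|_2$ for every
$\DD_{j-1}$-measurable function $\vphi$.
\item[(iv)] The partition $\DD_j$ refines $\DD_{j-1}$, and $\Omega_j$ and $h_j$ are
$\DD_j$-measurable. The cells have null boundary and Euclidean diameter at most
$2^{-j}$. The oscillation of $H_j$ on each product of two cells is at most $2^{-j}$,
and $\|\psi_j-\Ex_j\psi_j\|_2\le2^{-j}$.
\end{itemize}

Let us check that this is possible. Take a cell $P\subset\Omega_{j-1}$ of
$\DD_{j-1}$ with positive area, and a locally integrable $2L_j$-periodic function
$G$. As $a_j\to0$, the mean of $G\circ\tau_j$ over $P$ tends to the mean of $G$ over
a period. Further, the mean of $|G|\circ\tau_j$ over $P$ is at most $C_P$ times the
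mean of $|G|$. So, by Lemma \ref{lemmodel}, (i) holds as soon as $a_j$ and
$\lambda_j/a_j$ are small enough. Condition (ii) holds for small $a_j$. Condition
(iii) holds for small $\lambda_j$, since $\DD_{j-1}$ is finite. For (iv), intersect
the cells of $\DD_{j-1}$ with $\Omega_0\setminus\Omega_j$ and with the level sets of
$h_j$, and then with a fine grid.

Let $\Omega=\bigcap_j\Omega_j$. By (i) and \eqref{eqL}, $|\Omega|>0$. On $\Omega$,
the functions $h_j$ and $f_j$ converge uniformly to continuous functions $h$ and
$f$. We define $F=f(\Omega)$, and we let $\mu$ be the image under $f$ of area on
$\Omega$.

\begin{lemma}\label{lemgraph}
The compact set $F$ is contained in an intrinsic Lipschitz graph, and
$\mu\approx\HH^3|_F$.
\end{lemma}

\begin{proof}
Suppose that $w,w'\in\Omega_j$ satisfy $h_{j-1}(w)=h_{j-1}(w')$, $\tau_j(w)\in I_i$
and $\tau_j(w')\in I_{i'}$. By \eqref{eqgroup},
\begin{equation}\label{eqrescale}
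f_j(w')^{-1}f_j(w)=\delta_{a_j}\bigl(i-i',\eta,\tau-2(i+i')\eta\bigr),
\end{equation}
where now $\eta=(y-y')/a_j$ and $\tau=\tau_j(w)-\tau_j(w')$.

Let $w,w'\in\Omega$ with $h(w)\neq h(w')$, and let $j$ be the first index such that
$h_j(w)\ne h_j(w')$. Then $i+i'=1$ and $|\tau|\ge24$, so $|\eta|\ge4$ or
$|\tau-2\eta|\ge16$. Hence $d(f_j(w),f_j(w'))\ge4a_j$. Since
$\sum_{l>j}a_l\le a_j/99$, we get $d(f(w),f(w'))\ge3a_j$ and
$|h(w)-h(w')|\le3a_j/2$. Thus \eqref{eqcone} holds with $\beta=1/2$.
\end{proof}

\subsection{The operators $T_j$}

\begin{lemma}\label{lemTj}
For $1<p<\infty$, the operators $T_j$ are bounded in $L^p$ uniformly in $j$. If
$j\ge2$ and $\vphi$ is $\DD_{j-2}$-measurable, then
\begin{equation}\label{eqfreeze}
\|T_j\vphi-\vphi\,\psi_j\|_2+\|T_j^*\vphi-\vphi\,\psi_j^*\|_2\lesssim2^{-j}\|\vphi\|_2.
\end{equation}
\end{lemma}

\begin{proof}
The restriction of $k$ to $\W$ is smooth away from $0$, odd in $y$, and
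homogeneous of degree $-3$ for the dilations $(ry,r^2t)$. By the classical theory
of singular integrals with mixed homogeneity \cite{FR}, convolution with
$k_{r,R}|_\W$ is bounded in $L^p(\W)$ uniformly in $r$ and $R$.

Write $k_j=k_{\lambda_j,a_j}+k_{a_j,\lambda_{j-1}}$. The first kernel only connects
points with the same value $c$ of $h_j$. By \eqref{eqgroup}, the area preserving
map $(y,t)\mapsto(y,t-4cy)$ turns the corresponding operator on $\{h_j=c\}$ into a
restriction of one of the above convolutions.

In the second kernel, replace $f_j$ by $f_{j-1}$. Each point moves by at most
$a_j$, so the error is at most $Ca_j\bigl(a_j+d(f_j(w),f_j(w'))\bigr)^{-4}$. By
\eqref{eqgrowth} and Schur's test, this error defines a uniformly bounded
operator. The new kernel only connects points with the same value of $h_{j-1}$,
because $\lambda_{j-1}<a_{j-1}$, and it is treated like the first one.

We turn to \eqref{eqfreeze}. Let $w\in\Omega_j\setminus Z_{j-1}$, and let $D$ be the
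closed Euclidean disc with center $w$ and radius $6\lambda_{j-1}$. Then
$D\subset\Omega_{j-1}$, and both $\vphi$ and $h_{j-1}$ are constant on $D$. By
\eqref{eqgroup}, if $|a|,|a'|\le1$ and $d(we_a,w'e_{a'})\le\lambda_{j-1}$, then
$w'\in D$. So, within the range of $k_j$, the graph of $h_j$ coincides with a
translated and dilated copy of the periodic model. By \eqref{eqrescale} and a
change of variables,
$$T_j\vphi(w)=\vphi(w)\psi_j(w),\qquad T^*_j\vphi(w)=\vphi(w)\psi^*_j(w).$$
These identities are trivial for $w\notin\Omega_j$. By H\"older's inequality and
the $L^4$ bounds for $T_j$, $T_j^*$, $\psi_j$ and $\psi_j^*$, the left hand side of
\eqref{eqfreeze} is at most $C|Z_{j-1}|^{1/4}\|\vphi\|_\infty$. Now apply (iii).
\end{proof}

\subsection{Contradiction}
Suppose that $F$ is not removable. By Lemmas \ref{lemrep} and \ref{lemgraph},
there is a non-zero $g\in L^\infty(\mu)$ with $|g|\le1$ and
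$\|T(g\mu)\|_{L^\infty(\He)}\le1$. We regard $g$ as a function on $\Omega_0$ which
vanishes outside $\Omega$. Put
$$g_j=\Ex_jg,\qquad b_j=g_j-g_{j-2}.$$
Then $g_j\to g$ in $L^2$ and $\sum_j\|b_j\|_2^2\le2$. All the sums below run over
$2\le j\le N$ unless indicated, and the constants do not depend on $N$.

First we show that
\begin{equation}\label{eqtotal}
\Bigl\|\sum T_jg_j\Bigr\|_\infty\lesssim1.
\end{equation}
Given $w\in\Omega_2$, let $m\le N$ be the last index with $w\in\Omega_m$. The terms
with $j>m$ vanish at $w$. For $j\le m$, conditions (iv) and (ii) give
$$T_jg_j(w)=T_jg(w)+O(2^{-j})=\int k_j\bigl(q^{-1}f_m(w)\bigr)\,g(q)\,d\mu(q)+O(2^{-j}).$$
Since $\sum_{j=2}^mk_j=k_{\lambda_m,\lambda_1}$, the bound \eqref{eqtotal} follows
from Lemma \ref{lemtrunc}. Here we use that, by \eqref{eqgrowth}, smooth and sharp
truncations differ by a bounded amount.

Next we show that the variation of $g$ makes a bounded contribution:
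\begin{equation}\label{eqb}
\Bigl\|\sum T_jb_j\Bigr\|_2\lesssim1.
\end{equation}
We split
$$T_jb_j=(I-\Ex_j)T_jb_j+(\Ex_j-\Ex_{j-2})T_jb_j+\Ex_{j-2}T_jb_j.$$
The first term is $O(2^{-j})$ by (iv). The middle terms with indices of the same
parity are orthogonal. So, by Lemma \ref{lemTj}, their sum has norm at most
$C(\sum\|b_j\|_2^2)^{1/2}$. For the last term, let $\vphi$ be
$\DD_{j-2}$-measurable. By \eqref{eqfreeze} and (i),
$$|\langle T_jb_j,\vphi\rangle|=|\langle b_j,T_j^*\vphi\rangle|\lesssim
\bigl(L_j^{-1/2}+2^{-j}\bigr)\|b_j\|_2\,\|\vphi\|_2.$$
Hence $\sum\|\Ex_{j-2}T_jb_j\|_2\lesssim1$, by Cauchy--Schwarz and \eqref{eqL}. This
proves \eqref{eqb}.

Subtracting \eqref{eqb} from \eqref{eqtotal} and using \eqref{eqfreeze}, we obtain
$\|\sum g_{j-2}\,\psi_j\|_2\lesssim1$. Consider the martingale differences
$$d_j=g_{j-2}\,(\Ex_j-\Ex_{j-1})\psi_j.$$
By (i) and (iv), $\|g_{j-2}\,\psi_j-d_j\|_2\lesssim L_j^{-1}+2^{-j}$, which is
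summable. Thus $\sum\|d_j\|_2^2=\|\sum d_j\|_2^2\lesssim1$, and then also
$\sum\|g_{j-2}\,\psi_j\|_2^2\lesssim1$. The lower bound in (i) now gives
$$\sum_{j=2}^\infty\frac{\log L_j}{L_j}\int_\Omega g_{j-2}^2<\infty.$$
But $\int_\Omega g_{j-2}^2\to\|g\|_2^2>0$, and this contradicts \eqref{eqL}. So $F$
is removable. Together with Lemma \ref{lemgraph}, this proves Theorem \ref{thmB}.
\qed

\section{Proof of Theorem \ref{thmC} using the minimum principle}

We return to a general group $\G$. Let $E$ be compact, $s$-AD-regular and
uniformly disconnected with constant $\ve$, and suppose that $E$ is not removable.

For $\Lambda\ge1$, let $\AZ_\Lambda$ be the family of $\Lambda$-Lipschitz functions
$u$ on $\G$ such that $u(0)=0$ and $\sigma=\Delta u$ is a positive measure with the
following properties: its support $S$ contains $0$ and is uniformly disconnected
with constant $\ve$, and $\sigma(B(p,r))\ge r^s/\Lambda$ for all $p\in S$ and $r>0$.
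This family is compact for locally uniform convergence. Indeed, the lower bound
forces the supports to converge along with the measures, and uniform
disconnectedness passes to the limit.

By a \emph{blow-up} of $u$ at $p$ we mean a subsequential limit, as $r\to0$, of the
functions $q\mapsto(u(p\,\delta_rq)-u(p))/r$. The blow-ups of $u\in\AZ_\Lambda$ at
points of $S$ belong to $\AZ_\Lambda$. The set $S$ is closed and totally
disconnected, and $\G$ is homeomorphic to a Euclidean space of dimension at least
$3$. So $\G\setminus S$ is connected and dense, and $0$ has a bounded open
neighborhood $O$ with $\partial O\cap S=\varnothing$.

First we find a non-negative function in some $\AZ_\Lambda$. Let $g$ be given by
Lemma \ref{lemrep}. A blow-up of $\pm U(g\,\HH^s|_E)$ at a Lebesgue point of $g$
where $g\ne0$ is a function $u$ in some $\AZ_{\Lambda'}$. With $\sigma$, $S$ and $O$
as above, $S\cap O$ is compact, and $\sigma|_O=\vphi\,\sigma$ for a test function
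$\vphi$. By \eqref{eqloc}, $U(\sigma|_O)$ has a Lipschitz representative. It is
negative and harmonic outside $S\cap O$, and it vanishes at infinity. So it attains
its minimum on $S\cap O$. A blow-up at a minimum point is non-negative and belongs
to $\AZ_\Lambda$ for some $\Lambda$, which we now fix.

For $v\in\R^n$, let $z_v:\G\to\R$ be the group homomorphism with $\nabla z_v=v$. It
is harmonic and homogeneous of degree $1$. The set
$$\mathcal V=\{v\in\R^n:\ u\ge z_v\text{ on $\G$ for some }u\in\AZ_\Lambda\}$$
is compact and contains $0$. We reach a contradiction by showing that it is open.

Let $u\in\AZ_\Lambda$ with $u\ge z_v$, and let $S$ and $O$ be the associated sets.
The function $u-z_v$ is non-negative, harmonic in $\G\setminus S$, and not
identically zero. By the strong minimum principle it is positive in
$\G\setminus S$, and in particular on $\partial O$. It vanishes at $0$. Hence, for
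all $v'$ close to $v$, the minimum of $u-z_{v'}$ over $\overline O$ is smaller than
its minimum over $\partial O$. By the minimum principle in $O\setminus S$, it is
attained at some $p\in S\cap O$. Any blow-up of $u$ at $p$ belongs to $\AZ_\Lambda$
and lies above $z_{v'}$. Thus $v'\in\mathcal V$, as required. \qed

\end{document}
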